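\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Prop}{Proposition}
\newtheorem{Cor}{Corollary}
\newenvironment{Proof}{\par\noindent{\bf Proof.}}{\hfill$\scriptstyle\blacksquare$\medskip}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ii}{\mathrm i}
\newcommand{\pd}{\partial}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\up}{\uparrow}
\newcommand{\dn}{\downarrow}

\begin{document}
\begin{center}
{\Large\bf Thermodynamic limit of the Haldane--Shastry chain\\[1mm] and completeness of spinons}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}\noindent
We diagonalize the infinite Haldane--Shastry antiferromagnet, the frozen form of the fermionic spin Calogero--Sutherland system. The Hilbert space generated from its ground state by local operators is proved to be the even part of the Fock space of a free particle of spin $1/2$. The Hamiltonian, the translation and the Yangian generators are given explicitly in this space, and multi-spinon wave functions are expressed by means of the Dunkl kernel.
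\end{abstract}

\section{Introduction}

Limits of the quantum Calogero--Sutherland (CS) system with infinitely many particles are usually built algebraically. Uglov \cite{U} obtained one for fermions with spin from semi-infinite wedges. Nazarov and Sklyanin \cite{NS} and Sergeev and Veselov \cite{SV} carried Dunkl operators over to a bosonic Fock space. Khoroshkin and Matushko \cite{KM,KM2} did this for fermions, passing to finite systems through matrix elements of vertex operators. These constructions produce commuting Hamiltonians. They do not describe the Hilbert space of the infinite system at positive density, which is generated from the ground state by local observables.

We describe this space for the strong coupling limit of the system with spin $1/2$, in which the particles freeze on a lattice \cite{P}. This is the antiferromagnet of Haldane and Shastry (HS) \cite{H88,S88},
$$H=\sum_{i<j}\frac{\vec S_i\cdot\vec S_j}{(i-j)^2}.$$
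Its spectrum on a finite ring is known \cite{H91,HHTBP,BGHP}; see \cite{LPS,JLM} for recent work on the eigenvectors and their norms. Haldane \cite{H91} interpreted this spectrum as that of an ideal gas of spinons, the excitations of spin $1/2$ that Faddeev and Takhtajan \cite{FT} had proposed for the Heisenberg chain. Haldane and Zirnbauer \cite{HZ} computed the dynamical two-point function of the infinite chain and found that one spin operator creates two spinons. Their formula was extended in \cite{TH,YSAK}.

The levels of finite rings do not determine the infinite system, however. The chain is gapless, so local operators might put weight on spinons whose energies vanish in the limit. They might also miss some multi-spinon states, or reach them with extra multiplicity. We prove that none of this happens. The ground state representation is
$$
\cH\;\cong\bigoplus_{n=0,2,4,\dots}\mathrm{Sym}^n\Big(L^2\big(-\tfrac\pi2,\tfrac\pi2\big)\otimes\C^2\Big),
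$$
and on the $n$-th summand the Hamiltonian and the lattice translation are
$$
H=\frac12\sum_{a=1}^n\Big(\frac{\pi^2}4-p_a^2\Big),\qquad T=(-1)^{n/2}e^{\ii(p_1+\dots+p_n)}.
$$
Thus spinons exhaust the excitations, and there are no bound states. It follows that the ground state is pure and that the rest of the spectrum is absolutely continuous. A Plancherel theorem for the Heisenberg ferromagnet, whose ground state is a product state, was proved by Babbitt and Thomas \cite{BT}. We know of no earlier theorem of this kind for an antiferromagnetic chain with $SU(2)$ symmetry.

The proof starts from the wave function of a filled Fermi sea. We freeze $L$ of its variables at the sites of a ring and leave $n$ of them free. This is a lattice analog of the evaluation maps of \cite{KM}, and it gives vectors with at most $n$ spinons. The chain Hamiltonians act on them as CS operators with coupling $-1/2$ in the free variables. Such operators appear in the spinon description of conformal field theory \cite{BPS,BLS} and in the two-spinon problem of \cite{BGL}. The relation of the chain to conformal blocks and their null vectors was developed in \cite{CS,NCS,HSTN}. The identities we need are derived in Section 3.

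In Section 4 we show that these vectors converge and span $\cH$. The main difficulty is to separate different numbers of spinons after the limit. For this we use a second Hamiltonian, a sine-square deformation of the chain in the sense of \cite{Ka}. It preserves the spinon number and keeps a discrete spectrum in infinite volume. In Section 5 this operator and one Yangian generator determine the scalar product, which gives the main theorem.

\section{HS model}

\textbf{1.} Let $L$ be even and $h=\pi/L$. We label the sites of the ring by $j\in\Z+\frac12$, $|j|<L/2$. Each site carries a spin $\vec S_j$ acting in $\C^2$, and $P_{ij}=2\vec S_i\cdot\vec S_j+\frac12$ exchanges two spins. We write $\sigma_j=2S^z_j$, with values $+1={\up}$ and $-1={\dn}$. Put
$$
y_j=h^{-1}\tan hj,\qquad w(x,x')=\frac{1+h^2xx'}{x-x'}.
$$
Then $|y_j|\ge|j|$, $|y_i-y_j|\ge|i-j|$, and $y_j\to j$ as $L\to\infty$. Since $w(y_i,y_j)=h\cot h(i-j)$, we have
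\begin{equation}\label{equil}
\sum_{j\ne i}w(y_i,y_j)=0.
\end{equation}
The Hamiltonian and the Yangian generator \cite{HHTBP} are
$$
H_L=\sum_{i<j}\frac{h^2\,\vec S_i\cdot\vec S_j}{\sin^2h(i-j)},\qquad
\vec Q_L=-\sum_{i<j}w(y_i,y_j)\,\vec S_i\times\vec S_j .
$$

For $N=2d+2$ let $\Psi_N(x_1,\dots,x_N)\in(\C^2)^{\otimes N}$ be the Slater determinant of the one-particle states
$${\up},\ {\dn},\ x{\up},\ x{\dn},\ \dots,\ x^d{\up},\ x^d{\dn}.$$
It spans the top exterior power of $\C[x]_{\le d}\otimes\C^2$, so it is a singlet. Each of its nonzero components is, up to sign, the product of the Vandermonde determinants of the up variables and of the down variables. The unit vector
$$\Omega_L=Z_L^{-1}\Psi_L(y)$$
is the Gutzwiller projection of the Fermi sea, written in the coordinates $y_j$. It is the ground state of $H_L$ \cite{H88,S88,S92}. Denote its energy by $E_L$.
\medskip

\textbf{2.} For a local operator $A$ on the chain $\Z+\frac12$, the commutator $[H_L,A]$ converges in norm to
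$$\delta(A)=\sum_{i<j}(i-j)^{-2}[\vec S_i\cdot\vec S_j,A].$$
The interaction is two-body and summable. Hence $\ii\delta$ generates a group of automorphisms of the quasi-local algebra, for which local operators are analytic elements \cite[Theorem 6.2.4]{BR}.

Let $\omega$ be a limit point of the states $\omega_L=\langle\Omega_L,\,\cdot\;\Omega_L\rangle$. Limits are taken along the corresponding subsequence until Proposition \ref{unique}, where we show that $\omega$ is unique. The state $\omega$ is invariant under the dynamics, translations and rotations.

Let $(\cH,\Omega)$ be its GNS representation. It carries a Hamiltonian $H$, a unitary translation $T$ and a total spin $\vec S$, determined by
$$HA\Omega=\delta(A)\Omega,\qquad T\vec S_jT^{-1}=\vec S_{j+1},\qquad T\Omega=\Omega,\qquad \vec S\,\Omega=0.$$
The vectors $A\Omega$ with local $A$ are analytic for $H$, so they form a core.

For $v_L\in(\C^2)^{\otimes L}$ and $v\in\cH$ we write $v_L\to v$ if for each $\varepsilon>0$ there is a local $A$ such that
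$$\|v-A\Omega\|<\varepsilon,\qquad \limsup_L\|v_L-A\Omega_L\|<\varepsilon .$$
This convergence respects linear combinations, scalar products and rotations. It is also preserved by norm convergent sequences of operators.

\section{Polynomial spinon states}

\textbf{1.} Let $K_{ij}$ exchange the coordinates $x_i$ and $x_j$, so that $K_{ij}\Psi_N=-P_{ij}\Psi_N$. Write $x_{ij}=x_i-x_j$ and $\varpi(x)=1+h^2x^2$. For a polynomial $e$ of degree at most two, let $e(x,x')=e(x)-\frac12e'(x)(x-x')$ be its polarization, and put
$$\ell^e=e\,\pd-\tfrac d2\,e' .$$
For every operator $X$ on $\C[x]_{\le d}\otimes\C^2$ we have
\begin{equation}\label{trace}
\sum_iX_i\Psi_N=(\mathrm{tr}\,X)\Psi_N .
\end{equation}
In particular $\sum\ell_i^e$, $\sum\sigma_i\ell^e_i$ and $\sum\pd_i$ annihilate $\Psi_N$, and $\sum x_i\pd_i$ multiplies it by $d(d+1)$.

Introduce the operators
\begin{align*}
M^e_{ij}&=w(x_i,x_j)\Big(\ell^e_i-\ell^e_j-\frac{e(x_i,x_j)}{x_{ij}}(1-K_{ij})\Big),\\
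Y_{ij}&=w(x_i,x_j)(\sigma_i-\sigma_j)(1-K_{ij}),\\
D^e&=\varpi\big(e\,\pd^2+\tfrac12e'\pd-\tfrac{d^2}2e''\big)-\big(d-\tfrac12\big)\varpi'\ell^e .
\end{align*}
The first two are symmetric in $i,j$, and all three preserve polynomials.

\begin{Lemma}\label{local}
For each $i$ the following relations hold, with sums over $j\ne i$:
\begin{gather}
\sum_jM^e_{ij}\Psi_N=D^e_i\Psi_N,\qquad \sum_jY_{ij}\Psi_N=2\sigma_i\ell^\varpi_i\Psi_N,\label{loc}\\
\sum_j\frac{\vec S_j+\ii\,\vec S_i\times\vec S_j}{x_{ij}}\,\Psi_N=0.\label{null}
\end{gather}
\end{Lemma}

\begin{Proof}
Fix a nonzero component $\psi$ of $\Psi_N$. Let $A$ be the set of the other $d$ indices with the same spin as $i$, and $B$ the set of the $d+1$ indices with the opposite spin. Put
$$a_r=\sum_{j\in A}x_{ij}^{-r},\qquad b_r=\sum_{j\in B}x_{ij}^{-r},\qquad \kappa_j=K_{ij}\psi/\psi .$$
Then $\pd_i\psi=a_1\psi$, $\pd_i^2\psi=(a_1^2-a_2)\psi$, and $\kappa_j=-1$ for $j\in A$. Comparison of residues gives
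$$
\prod_{j\in A}\frac{t-x_j}{x_{ij}}\ \prod_{j\in B}\frac{x_{ij}}{t-x_j}=\sum_{j\in B}\frac{x_{ij}\kappa_j}{t-x_j}.
$$
Taking the value and two derivatives at $t=x_i$ we get
\begin{equation}\label{res}
\begin{gathered}
\sum_{j\in B}(1-\kappa_j)=d,\qquad\sum_{j\in B}\frac{1-\kappa_j}{x_{ij}}=a_1,\\
\sum_{j\in B}\frac{1-\kappa_j}{x_{ij}^2}=\frac{a_2+b_2-(a_1-b_1)^2}2 .
\end{gathered}
\end{equation}
Direct differentiation gives
$$\sum_j\frac{\pd_j\psi}{x_{ij}}=\frac{a_1^2-3a_2+b_1^2-b_2}2\,\psi.$$
Therefore on $\Psi_N$
\begin{gather*}
\sum_j(1-K_{ij})=3d,\qquad \sum_j\frac{1-K_{ij}}{x_{ij}}=3\pd_i,\\
\sum_j\Big(\frac{\pd_i-\pd_j}{x_{ij}}-\frac{1-K_{ij}}{x_{ij}^2}\Big)=\pd_i^2 .
\end{gather*}

Write $M^e_{ij}=w(x_i,x_j)X_{ij}$. With $e,e',e''$ evaluated at $x_i$,
$$
X_{ij}=e(\pd_i-\pd_j)+\big(e'x_{ij}-\tfrac12e''x_{ij}^2\big)\pd_j-\tfrac d2e''x_{ij}-\Big(\frac e{x_{ij}}-\frac{e'}2\Big)(1-K_{ij}).
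$$
The three identities above and (\ref{trace}) show that on $\Psi_N$
$$
\sum_jX_{ij}=(2d-1)\ell^e_i,\qquad \sum_j\frac{X_{ij}}{x_{ij}}=e\,\pd_i^2+\tfrac12e'\pd_i-\tfrac{d^2}2e''.
$$
Since $w(x_i,x_j)=\varpi(x_i)/x_{ij}-\frac12\varpi'(x_i)$, this proves the first relation in (\ref{loc}). The second follows in the same way from the first line of (\ref{res}).

Finally, (\ref{res}) gives
$$\sum_j\frac{\sigma_i-\sigma_j}{x_{ij}}(1+P_{ij})\Psi_N=2\sigma_i\pd_i\Psi_N=\sum_j\frac{\sigma_i+\sigma_j}{x_{ij}}\Psi_N .$$
As $(\sigma_i-\sigma_j)P_{ij}=-4\ii(\vec S_i\times\vec S_j)^z$, this is the $z$-component of (\ref{null}). The other components follow by rotation.
\end{Proof}

\textbf{2.} For even $n\ge0$ define
$$
\Psi^{(n)}_L(x_1,\dots,x_n)=Z_L^{-1}\prod_jy_j^{-n/2}\cdot\Psi_{L+n}(y,x_1,\dots,x_n).
$$
We regard it as a collection of vectors $\Psi^{(n)}_{L,\sigma}(x)$ of the ring, indexed by the spins $\sigma=(\sigma_1,\dots,\sigma_n)$ of the free variables. It is antisymmetric in the pairs $(x_a,\sigma_a)$, and $\Psi_L^{(0)}=\Omega_L$. The product form of the components gives the recursion
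\begin{equation}\label{rec}
\Psi^{(n+2)}_{L,\sigma\up\dn}(x,\xi,\xi')=\prod_{\sigma_a=\up}(\xi-x_a)\prod_{\sigma_a=\dn}(\xi'-x_a)\cdot V_L(\xi,\xi')\,\Psi^{(n)}_{L,\sigma}(x),
\end{equation}
where
$$
V_L(\xi,\xi')=\prod_j\Big(1-\frac{\xi+\xi'}{2y_j}-\frac{\xi-\xi'}{y_j}S^z_j\Big).
$$

Put $\chi_L(\xi)=\prod_j(1-\xi/y_j)$. This polynomial converges to $\cos\pi\xi$ locally uniformly. Two consequences of (\ref{rec}) will be used:
\begin{gather}
\Psi^{(n+2)}_L(x,\xi,\xi)=\chi_L(\xi)\prod_a(\xi-x_a)\,\Psi^{(n)}_L(x)\otimes({\up\dn}-{\dn\up}),\label{diag}\\
(\pd_\xi-\pd_{\xi'})\Psi^{(n+2)}_{L,\sigma\up\dn}(x,\xi,\xi')\Big|_{\xi=\xi'=y_j}=2\chi_L'(y_j)\prod_a(y_j-x_a)\,S^z_j\Psi^{(n)}_{L,\sigma}(x).\label{spin}
\end{gather}

Let $T_L$ be the cyclic shift of the ring, and let $d=(L+n)/2-1$. The unimodular map
$$g(x)=\frac{x\cos h+h^{-1}\sin h}{\cos h-hx\sin h}$$
sends $y_j$ to $y_{j+1}$ cyclically. The determinant $\Psi_{L+n}$ is unchanged if we substitute $g$ in each variable and multiply by the $d$-th powers of the denominators. The product of the denominators over the sites is $-1$, and a cycle of length $L$ is odd. Hence
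\begin{equation}\label{shift}
T_L\Psi^{(n)}_L(x)=(-1)^{(L+n)/2}\prod_a(\cos h-hx_a\sin h)^d\;\Psi^{(n)}_L(gx).
\end{equation}

\textbf{3.} Put $t(d)=-d(d+1)(4d-1)/6$ and $d_0=L/2-1$. The second Hamiltonian is the Hermitian operator
$$
C_L=\sum_{i<j}\frac{y_iy_j\,w(y_i,y_j)}{y_i-y_j}\,(1+P_{ij})+t(d_0).
$$
Its couplings are equal to $\dfrac{\sin^2hi+\sin^2hj}{2\sin^2h(i-j)}-\dfrac12$.

We use the Dunkl operators
$$\nabla^\pm_a=\pd_a\pm\frac12\sum_{b\ne a}\frac{1-K_{ab}}{x_{ab}}.$$
For $n=2m$ we also use the CS operator
$$
\hat C_0=\sum_a(x_a\pd_a)^2-\sum_{a<b}\Big(\frac{x_a^2\pd_a-x_b^2\pd_b}{x_{ab}}-\frac{x_ax_b}{x_{ab}^2}(1-K_{ab})\Big)+\frac{m(m-1)(4m+1)}6 .
$$

\begin{Prop}\label{kernel}
Each of the operators $H_L-E_L$, $Q^z_L$, $C_L$ acts on $\Psi^{(n)}_L$ as a permutation invariant operator in the variables $(x_a,\sigma_a)$. These operators preserve polynomials and change degrees by a bounded amount. As $L\to\infty$, their matrix elements in the monomial basis converge to those of
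$$
\hat H=\frac12\sum_a\Big(\frac{\pi^2}4+(\nabla_a^-)^2\Big),\quad
\hat Q=\frac\ii2\sum_a\sigma_a\nabla^-_a,\quad
\hat C=\hat C_0+\frac{\pi^2}4\sum_ax_a^2 .
$$
Moreover $C_L\Omega_L=0$.
\end{Prop}

\begin{Proof}
We have
\begin{align*}
D^{x^2}x^r&=(r^2-d^2)x^r+h^2(r-d)(r-d+1)x^{r+2},\\
D^{1}x^r&=r(r-1)x^{r-2}+h^2r(r-2d)x^r .
\end{align*}
Both operators preserve $\C[x]_{\le d}$, and their traces on this space are $t(d)$ and $h^2t(d)$.

Apply (\ref{loc}) to $\Psi_{L+n}$. Sum over the $L$ frozen variables, and subtract the sum over the $n$ free variables. The terms joining a frozen and a free variable cancel. By (\ref{trace}), the sum of $D^e_i$ over the frozen variables can be replaced by $2\,\mathrm{tr}\,D^e-\sum_aD^e_a$, with the trace taken on $\C[x]_{\le d}$. By (\ref{equil}), the terms $\ell^e_i-\ell^e_j$ with both indices frozen add up to zero. So on $\Psi^{(n)}_L$
\begin{equation}\label{ker}
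\sum_{i<j}\frac{w(y_i,y_j)\,e(y_i,y_j)}{y_i-y_j}(1+P_{ij})=\sum_aD^e_a-\sum_{a<b}M^e_{ab}-\mathrm{tr}\,D^e .
\end{equation}
The same argument gives
$$4\ii\,Q^z_L=\sum_{a<b}Y_{ab}-2\sum_a\sigma_a\ell^\varpi_a .$$

Now let $L\to\infty$, so that $hd\to\pi/2$ and $\ell^\varpi\to\pd$. The last formula gives $\hat Q$.

For $e=\varpi$ the left side of (\ref{ker}) equals $2H_L-h^2\vec S^{\,2}$ up to a constant. We fix the constant by subtracting the case $n=0$. We have $D^\varpi\to\pd^2-\pi^2/4$ and $2h^2(t(d_0)-t(d))\to n\pi^2/2$. Together with
$$\sum_a(\nabla^-_a)^2=\sum_a\pd_a^2-\sum_{a<b}\Big(\frac{\pd_a-\pd_b}{x_{ab}}-\frac{1-K_{ab}}{x_{ab}^2}\Big)$$
this gives $\hat H$.

For $e=x^2$ the case $n=0$ says that $C_L\Omega_L=0$. In general $d=d_0+m$, and the constant terms add up to
$$-nd^2+\binom n2d-t(d)+t(d_0)=\frac{m(m-1)(4m+1)}6 .$$
Among the terms containing $h^2$, only $h^2d^2\sum x_a^2$ survives in the limit. This gives $\hat C$.
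\end{Proof}

\begin{Lemma}\label{eig}
For $n\ge2$, the eigenvalues of $\hat C_0$ on homogeneous polynomials of degree $k$ are at least
$$\frac1n\Big(k-\frac{n(n-1)}4\Big)^2-\frac n8 .$$
\end{Lemma}

\begin{Proof}
For $u\ge v$, the two-body operator in $\hat C_0$ sends $x_a^ux_b^v$ to
\begin{equation}\label{tri}
u\,x_a^ux_b^v+\sum_{0<r<u-v}(u-v-r)\,x_a^{u-r}x_b^{v+r}.
\end{equation}
Hence $\hat C_0$ is triangular with respect to the dominance order on sorted exponents. Its diagonal entry for the exponents $\lambda_1\ge\dots\ge\lambda_n$ is $\sum_a(\lambda_a-\frac{n-a}2)^2-\frac n8$. The bound follows from the Cauchy--Schwarz inequality.
\end{Proof}

\section{The limit}

\textbf{1.} Consider sequences of operators that are linear combinations of products of a bounded number of spin operators. Call such a sequence \emph{regular} if its arrays of coefficients converge in $\ell^1$. Regular sequences converge in norm and form an algebra.

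The operators $J_k=\sum_jy_j^{-k}S_j^z$ are regular for $k\ge2$. The operator $J_1$ is not, but commutation with $J_1$ preserves regularity.

\begin{Lemma}\label{reg}
There is a regular sequence $A_L$ such that $J_1\Omega_L=A_L\Omega_L$. The norms $\|e^{zJ_1}\Omega_L\|$ are bounded uniformly in $L$ and locally uniformly in $z\in\C$.
\end{Lemma}

\begin{Proof}
Fix a set $R$ of three sites, and put $\vec B=\sum_{j\notin R}\vec S_j/y_j$. For $i\in R$ the sequence
$$\frac1{y_i-y_j}+\frac1{y_j}=\frac{y_i}{y_j(y_i-y_j)},\qquad j\notin R,$$
converges in $\ell^1$, by dominated convergence. Sum (\ref{null}) over $i\in R$, and write $\vec S_R=\sum_{i\in R}\vec S_i$. We find that each component of
$$(3\vec B+\ii\,\vec S_R\times\vec B)\,\Omega_L$$
is a regular sequence applied to $\Omega_L$.

On triples of vectors, the operator $\ii\,\vec S_R\times$ is, up to sign, the scalar product of $\vec S_R$ with a spin one. Since $\vec S_R$ has spin at most $3/2$, the norm of this operator is at most $5/2$. So $3+\ii\,\vec S_R\times$ is invertible, and the entries of its inverse act on the sites of $R$. This proves the first statement.

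Each monomial of $A_L$ involves a bounded number of sites, and $|y_j^{-1}|\le2$. Hence $\|e^{zJ_1}A_Le^{-zJ_1}\|\le ce^{c|z|}$ with $c$ independent of $L$. The vector $v(z)=e^{zJ_1}\Omega_L$ satisfies $v'=e^{zJ_1}A_Le^{-zJ_1}v$. Gronwall's inequality along rays gives the bound.
\end{Proof}

\begin{Prop}\label{conv}
The vectors $\Psi^{(n)}_{L,\sigma}(x)$ converge, with all derivatives and locally uniformly in $x\in\C^n$, to entire $\cH$-valued functions $\Psi^{(n)}_\sigma(x)$. Let $\cH_{\le n}$ be the closed span of the values of $\Psi^{(n')}_\sigma$ for $n'\le n$. Then
\begin{equation}\label{sel}
S_j^\alpha\,\cH_{\le n}\subset\cH_{\le n+2},\qquad T\Psi^{(n)}(x)=(-1)^{n/2}\Psi^{(n)}(x_1+1,\dots,x_n+1),
\end{equation}
and the union of the spaces $\cH_{\le n}$ is dense in $\cH$.
\end{Prop}

\begin{Proof}
Suppose first that $\sum\sigma_a=0$. By (\ref{rec}) and antisymmetry, $\Psi^{(n)}_{L,\sigma}$ is a fixed polynomial in $x$ times a product of operators $V_L$ applied to $\Omega_L$. As a power series,
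$$
V_L(\xi,\xi')=\exp\Big(-\sum_{k\ge1}\frac{\xi^k+\xi'^k}{2k}\sum_jy_j^{-k}-\sum_{k\ge1}\frac{\xi^k-\xi'^k}k\,J_k\Big).
$$
The sums $\sum_jy_j^{-k}$ converge as $L\to\infty$, and the one with $k=1$ vanishes. So each Taylor coefficient at the origin is a polynomial in the $J_k$, with convergent coefficients, applied to $\Omega_L$.

For a regular sequence $B_L$, Lemma \ref{reg} gives
$$J_1B_L\Omega_L=([J_1,B_L]+B_LA_L)\Omega_L .$$
By induction, each Taylor coefficient is a regular sequence applied to $\Omega_L$, and therefore converges.

The inequality $|(1-u)e^u|\le e^{|u|^2/2}$ shows that $V_L(\xi,\xi')e^{(\xi-\xi')J_1}$ is bounded in norm, uniformly in $L$ and locally uniformly in $\xi,\xi'$. By Lemma \ref{reg}, the functions $\Psi^{(n)}_{L,\sigma}$ are bounded in the same sense. Cauchy's estimates now give the convergence.

Since $n$ is even, the rotated vectors of weight zero span $(\C^2)^{\otimes n}$. As $\Psi_{L+n}$ is a singlet, the convergence extends to all $\sigma$.

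The relations (\ref{diag}) and (\ref{spin}) pass to the limit, with $\chi=\cos\pi\xi$ and $\chi'(j)=\pm\pi$. The second of them, together with rotation invariance, gives the inclusion in (\ref{sel}). Density follows because $\Omega$ is cyclic.

By (\ref{shift}) with $n=0$, the operator $(-1)^{L/2}T_L$ fixes $\Omega_L$. So $v_L\to v$ implies $(-1)^{L/2}T_Lv_L\to Tv$. The formula for $T$ is then the limit of (\ref{shift}).
\end{Proof}

\textbf{2.} Put $\Delta(x)=\prod_{a<b}(x_a-x_b)$. An antisymmetric function with values in $(\C^2)^{\otimes n}$ that vanishes for $x_{n-1}=x_n$ vanishes on all diagonals. It is therefore $\Delta$ times a symmetric function.

\begin{Prop}\label{unique}
The states $\omega_L$ converge.
\end{Prop}

\begin{Proof}
Put $f_n(x)=\langle\Omega,\Psi^{(n)}(x)\rangle$. Iterating (\ref{spin}) and its rotations expresses the expectation of any product of spins at distinct sites through derivatives of these functions. So it suffices to show that $f_n$ does not depend on the limit point $\omega$.

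We have $f_0=1$. Each $f_n$ is a singlet, and $\hat Cf_n=0$ by Proposition \ref{kernel}. Suppose that two limit points give the same $f_{n-2}$. By (\ref{diag}), the difference of their functions $f_n$ is divisible by $\Delta$.

If this difference is nonzero, its lowest homogeneous term is a singlet of degree at least $\binom n2$, divisible by $\Delta$ and annihilated by $\hat C_0$. By Lemma \ref{eig} this requires $n=2$ and degree one. But then the term is $x_{12}$ times a constant symmetric tensor, which is a triplet. This is a contradiction.
\end{Proof}

\textbf{3.} Let $\cE_n$ be the space of linear functionals on antisymmetric $(\C^2)^{\otimes n}$-valued power series that involve finitely many Taylor coefficients. For $\varphi\in\cE_n$ put $\pi(\varphi)=\varphi(\Psi^{(n)})\in\cH$, and extend $\pi$ to $\bigoplus_n\cE_n$ by linearity. Define
$$\cV_{\le n}=\sum_{n'\le n}\pi(\cE_{n'}),\qquad \cV=\bigcup_n\cV_{\le n},\qquad \cV_n=\cV_{\le n}\cap\cV_{\le n-2}^\perp ,$$
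with $\cV_0=\C\Omega$. The space $\cV_{\le n}$ is dense in $\cH_{\le n}$.

\begin{Prop}\label{split}
The formulas
$$H\pi(\varphi)=\pi(\varphi\circ\hat H),\qquad Q\pi(\varphi)=\pi(\varphi\circ\hat Q),\qquad C\pi(\varphi)=\pi(\varphi\circ\hat C)$$
define symmetric operators on $\cV$, and the first is the restriction of the Hamiltonian $H$. The space $\cV$ is the orthogonal algebraic direct sum of the spaces $\cV_n$. Each $\cV_n$ is invariant under $H$, $Q$, $C$ and $\vec S$.
\end{Prop}

\begin{Proof}
Let $\pi_L(\varphi)=\varphi(\Psi_L^{(n)})$. By Propositions \ref{kernel} and \ref{conv},
$$C_L\pi_L(\varphi)\to\pi(\varphi\circ\hat C).$$
Since $C_L$ is Hermitian,
$$\langle\pi(\varphi\circ\hat C),\pi(\varphi')\rangle=\langle\pi(\varphi),\pi(\varphi'\circ\hat C)\rangle$$
for all $\varphi,\varphi'\in\bigoplus\cE_n$. This shows that $C$ is well defined and symmetric. The same argument applies to $\hat Q$ and $\hat H$.

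For local $A$ we also have
$$
\langle\delta(A)\Omega,\pi(\varphi)\rangle=\lim\langle A\Omega_L,(H_L-E_L)\pi_L(\varphi)\rangle=\langle A\Omega,\pi(\varphi\circ\hat H)\rangle .
$$
The vectors $A\Omega$ form a core. So $\pi(\varphi)$ lies in the domain of $H$, and $H$ acts on it as stated.

The operator $\hat C$ does not lower degrees, and its degree preserving part is $\hat C_0$. Hence its transpose preserves the finite-dimensional spaces of functionals of bounded order. By Lemma \ref{eig}, the generalized eigenspaces of this transpose in $\cE_n$ are finite-dimensional. Being symmetric, $C$ is therefore diagonalizable on $\cV_{\le n}$, with finite-dimensional and mutually orthogonal eigenspaces.

Take an eigenvector $v\in\cV_{\le n}$. It is orthogonal to all eigenspaces of $C$ in $\cV_{\le n-2}$ except possibly one, and that one is finite-dimensional. So the projection of $v$ to $\cH_{\le n-2}$ lies in $\cV_{\le n-2}$. This proves that $\cV_{\le n}=\cV_{\le n-2}\oplus\cV_n$.

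Finally, a symmetric operator that preserves every $\cV_{\le n}$ preserves every $\cV_n$.
\end{Proof}

\section{Realization in the spinon Fock space}

\textbf{1.} We recall two facts on Dunkl operators with positive multiplicity \cite{D,O}.

First, the pairing $(F,G)\mapsto(F(\nabla^+)G)(0)$ on polynomials is symmetric, permutation invariant and nondegenerate in each degree.

Second, there is a unique entire function $\mathsf E(x,p)$, the Dunkl kernel, such that
$$\nabla_a^+\mathsf E=\ii p_a\mathsf E,\qquad \mathsf E(0,p)=1 .$$
It is invariant under simultaneous permutations of $x$ and $p$.

Let $\epsilon_\sigma$ be the standard basis of the space dual to $(\C^2)^{\otimes n}$. We identify this space with a product of $n$ spins $\vec s_a$ of size $1/2$, so that $s_a^z\epsilon_\sigma=-\frac12\sigma_a\epsilon_\sigma$. Let $G_n$ be the space of polynomials $F=\sum_\sigma F_\sigma(p)\epsilon_\sigma$ that are invariant under simultaneous permutations of momenta and spins. The formula
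\begin{equation}\label{pair}
\Delta\cdot g\ \longmapsto\ \sum_\sigma\big(F_\sigma(-\ii\nabla^+)g_\sigma\big)(0)
\end{equation}
identifies $G_n$ with the restrictions of the functionals from $\cE_n$ to the series divisible by $\Delta$.

A functional that vanishes on these series factors through restriction to $x_{n-1}=x_n$. By (\ref{diag}), $\pi$ maps it into $\cV_{\le n-2}$. So $\pi$, followed by the projection to $\cV_n$, induces a surjection
$$\iota_n:G_n\to\cV_n .$$

A direct computation gives $\nabla^-_a\circ\Delta=\Delta\circ\nabla^+_a$. Transposition with respect to (\ref{pair}) turns $\nabla_a^+$ into $\ii p_a$. It turns $x_a$ into $-\ii\nabla^+_a$, taken in the variables $p$. Hence $\iota_n$ intertwines $H$, $Q$, $\vec S$ with the multiplication operators
\begin{equation}\label{free}
\frac12\sum_a\Big(\frac{\pi^2}4-p_a^2\Big),\qquad\sum_ap_as_a^z,\qquad\sum_a\vec s_a .
\end{equation}

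\textbf{2.} On the cube $I^n$, where $I=(-\pi/2,\pi/2)$, put
$$W(p)=\prod_{a<b}|p_a-p_b|\ \prod_a\Big(\frac{\pi^2}4-p_a^2\Big)^{-1/2}.$$

\begin{Prop}\label{form}
For each even $n\ge2$ there is a constant $c_n>0$ such that
$$\langle\iota_nF,\iota_nF'\rangle=c_n\int_{I^n}\langle F(p),F'(p)\rangle\,W(p)\,dp,\qquad F,F'\in G_n .$$
\end{Prop}

\begin{Proof}
Denote the left side by $\mathsf B(F,F')$. The operators (\ref{free}) are symmetric for $\mathsf B$. Taking commutators, we see that so are all the operators $X_k^\alpha=\sum_ap_a^ks_a^\alpha$.

Let $G_n^{\rm top}$ be the subspace of weight $n/2$, which we identify with the scalar symmetric polynomials. The subspace of weight $n/2-r$ is identified in the same way with $\C[p]^{S_r\times S_{n-r}}$. This ring is spanned by products of a symmetric polynomial in $p_1,\dots,p_r$ and a symmetric polynomial in all the variables. In other words, it is spanned by the vectors $X^-_{k_1}\cdots X^-_{k_r}F$ with $F\in G_n^{\rm top}$.

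Thus a Hermitian form for which all $X_k^\alpha$ are symmetric is determined by its restriction to $G_n^{\rm top}$. The right side of the proposition is such a form. So it is enough to compare the two sides on $G_n^{\rm top}$.

There $2X^z_k$ is multiplication by the $k$-th power sum. Hence
$$\mathsf B(F,F')=\phi(\bar FF'),\qquad\text{where}\quad\phi(F)=\mathsf B(1,F).$$
We find $\phi$ from the symmetry of $C$.

For a scalar symmetric polynomial $g$ we have $\hat C_0(\Delta g)=\Delta(\mathcal L+\kappa)g$. Here $\kappa=\Delta^{-1}\hat C_0\Delta$ is a real constant, and on symmetric polynomials
$$
\mathcal L=\sum_a(x_a\pd_a)^2+\sum_{a\ne b}\frac{x_a^2}{x_{ab}}\pd_a=\sum_a(x_a\nabla_a^+)^2+\frac{n-1}2\sum_ax_a\pd_a .
$$
The last expression shows that the transpose of $\mathcal L$ is the same operator in the variables $p$. Therefore $C-\kappa$ acts on $G_n^{\rm top}$ as
$$
\mathcal J=\mathcal L-\frac{\pi^2}4\sum_a(\nabla_a^+)^2=-\frac1W\sum_a\frac\pd{\pd p_a}\,W\Big(\frac{\pi^2}4-p_a^2\Big)\frac\pd{\pd p_a}.
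$$
Since $\mathcal J1=0$, we have $\phi(\mathcal JF)=\mathsf B(\mathcal J1,F)=0$ for all $F$.

By (\ref{tri}), $\mathcal J$ is triangular on the monomial symmetric polynomials $m_\mu$. Its diagonal entries $\sum_a(\mu_a^2+(n-a)\mu_a)$ are positive for $\mu\ne0$. So its image has codimension one, and $\phi$ is determined up to a factor. Integration against $W$ also vanishes on this image, because $W(\pi^2/4-p_a^2)$ vanishes at $p_a=\pm\pi/2$. This proves the formula with some $c_n\ge0$.

It remains to show that $\cV_n\ne0$. Let $n=2m$. On any $2m$ sites some configuration of the $S^z_j$ has positive probability in $\omega$, and it contains $m$ equal spins. By rotation invariance we may assume that they point down. Then $S^+_{j_1}\cdots S^+_{j_m}\Omega\ne0$ for these $m$ sites.

This vector lies in $\cH_{\le n}$ by (\ref{sel}), and it has weight $m$. The weights in $\cH_{\le n-2}$ are at most $m-1$. Hence $\cH_{\le n}\ne\cH_{\le n-2}$, and $c_n>0$.
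\end{Proof}

\textbf{3.} Let $\cF_n=\mathrm{Sym}^n(L^2(I)\otimes\C^2)$, and let $\cF$ be the Hilbert sum of the spaces $\cF_n$ over even $n\ge0$. Denote by $\mathrm{Sym}$ the average over simultaneous permutations of momenta and spins.

\begin{Theorem}\label{main}
The ground states of the HS rings of even length converge to a state $\omega$ of the infinite chain. Its GNS space admits a unitary map $U:\cH\to\cF$, with $U\Omega=1$, under which the Hamiltonian, the translation and the total spin act on $\cF_n$ by
$$
H=\frac12\sum_a\Big(\frac{\pi^2}4-p_a^2\Big),\qquad T=(-1)^{n/2}e^{\ii\sum_ap_a},\qquad\vec S=\sum_a\vec s_a .
$$
On the dense subspace $\cV$, the limit of the Yangian generator $\vec Q_L$ acts by $\sum_ap_a\vec s_a$.

The vector $U\Psi^{(n)}_\sigma(x)$ has no components with more than $n$ spinons. Its component in $\cF_n$ is
\begin{equation}\label{wave}
\sqrt{c_nW(p)}\;\Delta(x)\;\mathrm{Sym}\big(\mathsf E(x,p)\,\epsilon_\sigma\big).
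\end{equation}
\end{Theorem}

\begin{Proof}
Convergence of the states is Proposition \ref{unique}. Put $U\iota_nF=\sqrt{c_nW}\,F$. By Propositions \ref{split} and \ref{form}, this defines an isometry on $\cV$. Its domain is dense by Proposition \ref{conv}. Its image is dense because polynomials are dense in $L^2(I^n,W\,dp)$. So $U$ extends to a unitary map.

On $\cV$ the formulas for $H$, $\vec S$ and $Q^z$ are (\ref{free}), and the other components of $\vec Q$ are obtained by rotation. The multiplication operators are bounded on each $\cF_n$, so they are essentially self-adjoint on $U\cV$. The formulas for $H$ and $\vec S$ therefore hold for the self-adjoint operators.

The projection of $\Psi^{(n)}$ to the closure of $\cV_n$ is divisible by $\Delta$, by (\ref{diag}). The functional (\ref{pair}) maps it to $\iota_nF$. The same functional maps the function (\ref{wave}) to $\sqrt{c_nW}\,F$, by the definition of $\mathsf E$. The pairing is nondegenerate, so the two entire functions correspond under $U$.

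By (\ref{sel}), both $T$ and $T^{-1}$ preserve each $\cH_{\le n}$. So $T$ preserves each $\cF_n$. Since $\sum\nabla_a^+=\sum\pd_a$, shifting all the $x_a$ by one multiplies (\ref{wave}) by $e^{\ii\sum p_a}$. The vectors (\ref{wave}) span a dense subspace of $\cF_n$, and (\ref{sel}) gives the formula for $T$.
\end{Proof}

\begin{Cor}
The state $\omega$ is a pure ground state. The kernel of $H$ is $\C\Omega$. On $\Omega^\perp$ the spectrum of $H$ is $[0,\infty)$ and is purely absolutely continuous. An operator supported on $m$ sites creates at most $2m$ spinons from $\Omega$.
\end{Cor}

\begin{Proof}
On $\cF_n$ with $n>0$, the Hamiltonian is multiplication by a nonconstant polynomial with range $(0,n\pi^2/8]$. This gives the statements on the spectrum.

For a ground state, $e^{\ii tH}$ belongs to the von Neumann algebra generated by the observables \cite[Proposition 5.3.19]{BR}. An operator in the commutant therefore maps $\Omega$ to a multiple of $\Omega$. Since $\Omega$ is cyclic, such an operator is a scalar, and $\omega$ is pure.

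The last statement follows from (\ref{sel}).
\end{Proof}

\textbf{4. Comments.} By (\ref{spin}), the $2m$-spinon form factor of a product of $m$ spins at distinct sites is obtained from (\ref{wave}) at the doubled points $(j_1,j_1,\dots,j_m,j_m)$.

For $m=1$ we have $\mathsf E((j,j),p)=e^{\ii j(p_1+p_2)}$, so the squared form factor is proportional to $W$. Using $\|S_j^z\Omega\|^2=\frac14$ and $\int_{I^2}W\,dp=4\pi$, we get
$$
\langle S_j^z\Omega,e^{-\ii tH}S^z_{j+r}\Omega\rangle=\frac{(-1)^r}{16\pi}\int_{I^2}e^{\ii r(p_1+p_2)-\frac{\ii t}2(\frac{\pi^2}2-p_1^2-p_2^2)}\,W(p)\,dp .
$$
This is the formula of Haldane and Zirnbauer \cite{HZ}.

Two steps of the proof are specific to spin $1/2$. One is division by $\Delta$, and the other is the generation of $G_n$ by polarized vectors. We do not treat the $SU(s)$ chains with $s>2$ or the chain in a magnetic field. Nor do we claim that $\omega$ is the only ground state of the infinite chain.

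\end{document}
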